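\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\pv}{\operatorname{pv}}
\newcommand{\essspec}{\sigma_{\mathrm{ess}}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\cF}{\mathcal F}

\title[A short disproof of Kenig's conjecture]{A short disproof of Kenig's conjecture for the Laplace double-layer operator}
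\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof, free of computer assistance, of the theorem of Colbrook and Sadeghi that Kenig's spectral-radius conjecture fails in every dimension $d\ge2$. The proof gives more. For every $T>0$ there is a bounded simply connected Lipschitz domain with connected boundary whose double-layer operator on $L^2$ has the whole segment $[-\ii T,\ii T]$ in its Fredholm essential spectrum. Graphs of slope at most one already give $T=1/\sqrt3$. We add to a smooth graph a single sine wave of small slope and high frequency. An explicit correction of the density leaves the norm of its residual unchanged to second order, while a weighted energy increases at that order. This excludes a uniform resolvent bound, and rescaling then places approximate eigenvectors on one bounded boundary.
\end{abstract}

\maketitle
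{\small\tableofcontents}

\section{Introduction}\label{sec:introduction}

On the boundary $\Gamma$ of a bounded Lipschitz domain $\Omega\subset\R^d$, write $\sigma$ for surface measure and $n$ for the outward unit normal. The Dirichlet and Neumann problems for the Laplacian lead to the double-layer operator
\begin{equation}\label{eq:double-layer}
 (D_\Gamma\varphi)(X)=\frac1{|S^{d-1}|}\pv\int_\Gamma
 \frac{(X-Y)\cdot n(Y)}{|X-Y|^d}\varphi(Y)\dd\sigma(Y).
\end{equation}
It is classical \cite{CMM,Verchota} that $D_\Gamma$ is bounded on the complex space $L^2(\Gamma)=L^2(\Gamma,\mathrm d\sigma)$, that $D_\Gamma1=-1/2$, and that the adjoint is
\begin{equation}\label{eq:adjoint}
 (D_\Gamma^*\varphi)(X)=\frac1{|S^{d-1}|}\pv\int_\Gamma
 \frac{(Y-X)\cdot n(X)}{|X-Y|^d}\varphi(Y)\dd\sigma(Y).
\end{equation}
In particular, $D_\Gamma^*$ preserves the space $L^2_0(\Gamma)$ of densities with integral zero.

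We write $\essspec$ for the set of $\lambda$ at which an operator minus $\lambda$ fails to be Fredholm, and $r$ and $r_{\mathrm{ess}}$ for the spectral and essential spectral radii. Kenig's conjecture \cite[Problem~3.2.12]{Kenig} asserts that $r(D_\Gamma^*;L^2_0(\Gamma))<1/2$ when $\Gamma$ is connected. By \cite[Lemma~2.1]{CHPV}, this is the same as $r_{\mathrm{ess}}(D_\Gamma;L^2(\Gamma))<1/2$.

Colbrook and Sadeghi \cite[Theorem~1.1]{CS} disproved the conjecture. They found an $\varepsilon>0$ such that, for each $t\in[1/2,1/2+\varepsilon)$ and each $d\ge2$, some bounded simply connected Lipschitz domain in $\R^d$ with connected boundary has $\pm\ii t\in\essspec(D_\Gamma)$. Their proof is computer-assisted. We give a short analytic proof which applies to every $t$. For $L>0$, put
\begin{equation}\label{eq:threshold}
 m=\frac{\pi}{2\arctan L}>1,\qquad t_L=\frac1{\sqrt{m^2-1}}.
\end{equation}

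\begin{theorem}\label{thm:main}
For every $L>0$ and every integer $d\ge2$, there is a bounded simply connected Lipschitz domain $\Omega\subset\R^d$, with connected boundary $\Gamma$, such that
\begin{equation}\label{eq:main}
 \pm\ii t\in\essspec(D_\Gamma;L^2(\Gamma))\qquad\text{for all }t\in[0,t_L].
\end{equation}
Consequently,
\[
 r_{\mathrm{ess}}(D_\Gamma;L^2(\Gamma))\ge t_L,\qquad
 r(D_\Gamma^*;L^2_0(\Gamma))\ge t_L.
\]
\end{theorem}

Since $t_1=1/\sqrt3$, the case $L=1$ contains the theorem of \cite{CS}, with $\varepsilon=1/\sqrt3-1/2$ and one domain for all $t$. Since $t_L\sim\frac12\sqrt{\pi L}$ as $L\to\infty$, the essential spectral radius can be arbitrarily large.

The parameter $L$ bounds the slope of the boundary. The domain is a box with a modified top face,
\begin{equation}\label{eq:domain}
 \Omega=\{(x,x_d):x\in(-1,1)^{d-1},\ -L<x_d<h(x)\},
 \qquad \Lip(h)\le L.
\end{equation}
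The function $h$ vanishes near the edges, is smooth away from the origin, and satisfies $|h(x)|\le L|x|^2$.

\subsection{Known cases}
The conjectured bound is true for $C^1$ domains, where $D_\Gamma$ is compact \cite{FJR}. It was proved for convex domains by Fabes, Sand and Seo \cite{FSS}, and for small Lipschitz character by I.~Mitrea \cite{Mitrea}. Polygons are covered by the work of Shelepov \cite{Shelepov}, three-dimensional Lipschitz polyhedra by Elschner \cite{Elschner}, and their curvilinear versions by Chandler-Wilde, Hagger, Perfekt and Virtanen \cite{CHPV}.

In the other direction, Chandler-Wilde and Spence \cite{CWS} showed that the essential norm and the essential numerical radius have no universal bound. To our knowledge, \cite{CS} is the only earlier disproof of the conjecture itself. It nests two periodic graphs of large slope, identifies the limiting operators on product tori, and derives growth of the resolvent from a matrix inequality. That inequality is certified by interval arithmetic and exact computation, and Floquet theory is then used to leave the periodic setting.

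\subsection{The construction}
The main task concerns planar graphs. Let $K_F$ be twice the adjoint double-layer operator of the graph of $F$, written in the horizontal coordinate. We show that, for $0<t<t_L$, no estimate
\begin{equation}\label{eq:false-estimate}
 \norm u_2\le A\norm{(K_F-2\ii t)u}_2
\end{equation}
holds uniformly over smooth compactly supported $F$ with $|F'|<L$.

We add to $F$ a sine wave of frequency $N\to\infty$ which turns the tangent through an angle of about $\epsilon\cos Nx$. To first order in $\epsilon$, the graph operators respond through the Hilbert transform, which exchanges sines and cosines. We can therefore write down a correction of $u$ that preserves the residual $f=(K_F-2\ii t)u$ to first order. The second-order errors oscillate, so they affect squared norms only at order $\epsilon^3$.

The correction acts on a pair $V$, formed from $u$ and a companion function, by an explicit multiple of a unitary $2\times2$ matrix. As a result, a weighted energy $\int\omega(F')|V|^2$ increases at order $\epsilon^2$, provided that $\omega$ satisfies a scalar differential inequality. The weight must also vanish at $\pm L$, where there is no room to perturb the slope, and these two requirements lead to $t_L$. If \eqref{eq:false-estimate} held, the ratio of the energy to $\norm f_2^2$ would have a finite supremum. One perturbation of a nearly extremal pair $(F,u)$ would exceed it.

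Several ideas come from \cite{CS}: refining at a much finer scale while holding the residual fixed, following the density together with an auxiliary singular integral, and stopping the refinement to control the slope. So does the factorisation of the kernel in Section~\ref{sec:lifting}. The insertion of rescaled graphs in Section~\ref{sec:gluing} follows \cite{CS} and, before that, \cite{CWS}. The use of rapid oscillation to make the Hilbert transform act on one increment at a time is familiar from Bourgain \cite{Bourgain}, and the weight plays the role of a special function in Burkholder's method \cite{Burkholder}. The new ingredients are the explicit small-amplitude correction, the choice of energy, and the extremal argument. Together they replace the periodisation, the iterated limits and the certificate of \cite{CS}. We use no result of that paper, and the only deep input is the $L^2$ boundedness theorem of Coifman, McIntosh and Meyer \cite{CMM}.

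\subsection{Outline}
Section~\ref{sec:operators} proves two standard lemmas on Cauchy integrals. Section~\ref{sec:refinement} computes the effect of one refinement, and Section~\ref{sec:growth} uses it to refute \eqref{eq:false-estimate}. Section~\ref{sec:lifting} passes to graphs in $\R^d$. Section~\ref{sec:gluing} builds the domain and proves Theorem~\ref{thm:main}.

\section{Graph operators}\label{sec:operators}

Fix $L>0$, and let $\cF$ be the set of real $F\in C_c^\infty(\R)$ with $\norm{F'}_\infty<L$. In Sections~\ref{sec:operators}--\ref{sec:growth}, operators act on $L^2=L^2(\R,\mathrm dx)$.

\subsection{Horizontal coordinates}
For a real Lipschitz function $F$, put $z_F(x)=x+\ii F(x)$ and
\[
 (R_Fu)(x)=\frac1\pi\pv\int_\R\frac{u(y)}{z_F(x)-z_F(y)}\dd y,
 \qquad T_Fu=z_F'\,R_Fu.
\]
The theorem of \cite{CMM} states that $R_F$ is bounded on $L^2$, with a norm bound depending only on an upper bound for $\norm{F'}_\infty$. The kernels of $T_F$ and $T_{-F}$ are complex conjugates, so
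\begin{equation}\label{eq:JK}
 T_{\pm F}=J_F\pm\ii K_F,
\end{equation}
where $J_F$ and $K_F$ are bounded operators with real kernels. The kernel of $K_F$ is
\begin{equation}\label{eq:kernel}
 k_F(x,y)=\frac{F'(x)(x-y)-(F(x)-F(y))}{\pi|z_F(x)-z_F(y)|^2}.
\end{equation}

The operator $H=T_0$ is the Hilbert transform, with Fourier multiplier $-\ii\sgn$. For fixed $g\in L^2$, Plancherel's theorem gives $H(ge^{\pm\ii Nx})=\mp\ii ge^{\pm\ii Nx}+o(1)$ in $L^2$ as $N\to\infty$. Hence
\begin{equation}\label{eq:hilbert}
 H(g\cos Nx)=g\sin Nx+o(1),\qquad H(g\sin Nx)=-g\cos Nx+o(1).
\end{equation}

\subsection{Dependence on the graph}
The second assertion below is a form of the analytic dependence of the Cauchy integral on the graph, which goes back to \cite{Calderon,CMM}.

\begin{lemma}\label{lem:norm}
Let $F,G\in\cF$.
\begin{enumerate}
\item[(i)] The operator $T_F-H$ is compact, and $k_F$ is bounded and belongs to $L^2(\R^2)$.
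\item[(ii)] $\norm{T_F-T_G}\le C_L\norm{F'-G'}_\infty$, where $C_L$ depends only on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $T_F-H$ is
\[
 \ii\,\frac{F'(x)(x-y)-(F(x)-F(y))}{\pi(x-y)(z_F(x)-z_F(y))}.
\]
Its modulus is at most $C_F/(1+|x-y|)$, and it vanishes unless $x$ or $y$ lies in $\supp F$. It is therefore square integrable. Its imaginary part is $k_F$, which proves (i).

For (ii), the uniform operator bound allows us to assume that $\delta=\norm{F'-G'}_\infty$ lies in $(0,1/2)$. For complex $|\zeta|<1/2$ and $u,g\in C_c^\infty(\R)$, set
\[
 Z_\zeta=z_F+\ii\zeta\,\frac{G-F}\delta,\qquad
 B(\zeta)=\frac1{2\pi}\iint\frac{g(x)u(y)-g(y)u(x)}{Z_\zeta(x)-Z_\zeta(y)}\dd x\dd y.
\]
We have $1/2\le\re Z_\zeta'\le3/2$ and $|\im Z_\zeta'|\le L+1/2$. The integrand is thus uniformly bounded with compact support, and $B$ is holomorphic. By antisymmetry of the kernels, $B(0)=\int gR_Fu$ and $B(\delta)=\int gR_Gu$.

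In the variable $\tilde x=\re Z_\zeta(x)$, the curve $Z_\zeta$ is the graph of a function $\tilde F$ with slope at most $2L+1$. Then $B(\zeta)=\int\tilde gR_{\tilde F}\tilde u$, where $\tilde u\dd\tilde x=u\dd x$ and $\tilde g\dd\tilde x=g\dd x$. Hence $|B(\zeta)|\le C_L\norm u_2\norm g_2$. The Schwarz lemma gives $|B(\delta)-B(0)|\le4C_L\delta\norm u_2\norm g_2$, so $\norm{R_F-R_G}\le4C_L\delta$. Since $\norm{z_F'-z_G'}_\infty=\delta$, (ii) follows with a larger constant.
\end{proof}

\begin{lemma}\label{lem:weak}
Suppose that $F_N,F\in\cF$ and $\norm{F_N-F}_\infty\to0$.
\begin{enumerate}
\item[(i)] $R_{F_N}(z_{F_N}'g)\to R_F(z_F'g)$ in $L^2$ for every $g\in L^2$.
\item[(ii)] If $g_N\rightharpoonup0$ weakly in $L^2$, then $T_{F_N}g_N\rightharpoonup0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the uniform bounds, it suffices to prove (i) for $g\in C_c^\infty(\R)$. The quotient $Q_F(x,y)=(F(x)-F(y))/(x-y)$ is smooth and real, and
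\[
 \partial_y\log(1+\ii Q_F)=\frac1{x-y}-\frac{z_F'(y)}{z_F(x)-z_F(y)}.
\]
Integration by parts gives
\[
 R_F(z_F'g)(x)=Hg(x)+\frac1\pi\int_\R\log\bigl(1+\ii Q_F(x,y)\bigr)g'(y)\dd y,
\]
and likewise for $F_N$. The two logarithms differ by at most $|Q_{F_N}-Q_F|\le b_N(x-y)$, where
\[
 b_N(x)=2\min\{L,\norm{F_N-F}_\infty/|x|\}.
\]
Now (i) follows from $\norm{b_N*|g'|}_2\le\norm{b_N}_2\norm{g'}_1\to0$. For (ii), antisymmetry and (i) give
\[
 \int g\,T_{F_N}g_N=-\int g_N\,R_{F_N}(z_{F_N}'g)\rightarrow0
 \qquad(g\in L^2).\qedhere
\]
\end{proof}

\section{A small refinement}\label{sec:refinement}

Fix $t>0$, and put $\tau=2t$ and $\beta=\sqrt{1+\tau^2}$. In this section and the next, $C$ denotes constants that depend only on $L$ and $t$. To each pair $(F,u)\in\cF\times L^2$ we attach a residual $f$, a companion $v$ and a vector $V$:
\begin{equation}\label{eq:data}
 f=(K_F-\ii\tau)u,\qquad v=J_Fu+F'f,\qquad V=\binom{\beta u}{v}.
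\end{equation}
They satisfy $\norm f_2+\norm V_2\le C\norm u_2$. The term $F'f$ is included so that the update of $V$ will not involve $f$.

\subsection{The refined graph and density}
Fix such a pair and write $s=F'$. Let $0<\epsilon\le1$, and let $a\in C_c^\infty(\R)$ satisfy $0\le a\le1$. Set
\[
 \eta=\epsilon a\cos Nx,\qquad \xi=\epsilon a\sin Nx,\qquad
 w=\frac{\eta v-\xi u}{\ii\tau},
\]
with the dependence on $N$ suppressed. The refined pair is
\begin{equation}\label{eq:refinement}
 F_N=F+\frac{(1+s^2)\xi}{N},\qquad u_N=(1+s\eta)u+w.
\end{equation}
Let $f_N,v_N,V_N$ be attached to it by \eqref{eq:data}. All limits are taken as $N\to\infty$ with $F,u,a,\epsilon$ fixed. Both $F_N-F$ and $F_N'-s_N$ tend to zero uniformly, where $s_N=s+(1+s^2)\eta$. We note the identity
\begin{equation}\label{eq:tangent}
 1\pm\ii s_N=(1\pm\ii s)(1+s\eta\pm\ii\eta).
\end{equation}

For scalar or vector sequences in $L^2$, write $g_N\approx h_N$ if $r_N=g_N-h_N$ satisfies
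\begin{equation}\label{eq:negligible}
 \limsup_{N\to\infty}\norm{r_N}_2\le C\epsilon^2\norm u_2,\qquad
 \limsup_{N\to\infty}|\langle r_N,g\rangle|\le C\epsilon^3\norm u_2\norm g_2
\end{equation}
for every fixed $g\in L^2$. Such relations may be added. They may also be multiplied by $F_N'$, because $s$ is fixed and $\norm{F_N'-s}_\infty\le C\epsilon+o(1)$.

\subsection{The update of the pair}

\begin{proposition}\label{prop:update}
Suppose that $F_N\in\cF$ for all large $N$. Then
\begin{equation}\label{eq:update}
 f_N\approx f,\qquad
 V_N\approx W_N:=\bigl((1+s\eta)I+\ii M\bigr)V,\qquad
 M=\frac1\tau\begin{pmatrix}\xi&-\beta\eta\\-\beta\eta&-\xi\end{pmatrix}.
\end{equation}
Moreover, pointwise,
\begin{equation}\label{eq:modulus}
 |W_N|^2=\left(\frac{1+s_N^2}{1+s^2}+\frac{\epsilon^2a^2}{\tau^2}\right)|V|^2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:tangent}, we have in $L^2$
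\[
 u_N=z_{F_N}'\frac{u}{z_F'}+g_N+o(1),\qquad g_N=w-\ii\eta u.
\]
For the first term, Lemma~\ref{lem:weak}(i) and \eqref{eq:tangent} give
\[
 T_{F_N}\Bigl(z_{F_N}'\frac u{z_F'}\Bigr)=z_{F_N}'R_Fu+o(1)
 =(1+s\eta+\ii\eta)T_Fu+o(1).
\]
The second term satisfies $\norm{g_N}_2\le C\epsilon\norm u_2$, and $g_N\rightharpoonup0$ by the Riemann--Lebesgue lemma. Thus $(T_{F_N}-H)g_N\rightharpoonup0$ by Lemma~\ref{lem:weak}(ii), while Lemma~\ref{lem:norm} gives
\[
 \norm{(T_{F_N}-H)g_N}_2
 \le\norm{T_{F_N}-T_F}\norm{g_N}_2+\norm{(T_F-H)g_N}_2
 \le C\epsilon^2\norm u_2+o(1).
\]
Hence $T_{F_N}g_N\approx Hg_N$, and $Hg_N=Hw-\ii\xi u+o(1)$ by \eqref{eq:hilbert}. The same argument applies to $-F_N$ and $-F$, with $g_N=w+\ii\eta u$. We obtain
\[
 T_{\pm F_N}u_N\approx(1+s\eta\pm\ii\eta)T_{\pm F}u+Hw\mp\ii\xi u.
\]
By \eqref{eq:JK}, the sum and difference of these relations give
\begin{align}
 J_{F_N}u_N&\approx(1+s\eta)J_Fu-\eta K_Fu+Hw,\label{eq:J-update}\\
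 K_{F_N}u_N&\approx(1+s\eta)K_Fu+\eta J_Fu-\xi u.\label{eq:K-update}
\end{align}

Subtract $\ii\tau u_N$ from \eqref{eq:K-update}. The choice of $w$ yields
\[
 f_N\approx(1+s\eta)f+\eta J_Fu-\xi u-\ii\tau w
 =f+\eta v-\xi u-\ii\tau w=f.
\]
It follows that $F_N'f_N\approx s_Nf$. Add this to \eqref{eq:J-update}, and use $K_Fu=f+\ii\tau u$ and $s_N-\eta=s(1+s\eta)$, to get
\[
 v_N\approx(1+s\eta)v-\ii\tau\eta u+Hw.
\]
By \eqref{eq:hilbert}, $Hw=(\xi v+\eta u)/(\ii\tau)+o(1)$. Therefore
\[
 v_N\approx(1+s\eta)v-\frac\ii\tau\bigl(\beta^2\eta u+\xi v\bigr).
\]
This is the second component of $V_N\approx W_N$. The first holds with equality, by \eqref{eq:refinement}.

Finally, $M$ is real and symmetric, and $\xi^2+\eta^2=\epsilon^2a^2$ gives $M^2=(\eta^2+\epsilon^2a^2/\tau^2)I$. Thus
\[
 |W_N|^2=\bigl((1+s\eta)^2+\eta^2+\epsilon^2a^2/\tau^2\bigr)|V|^2.
\]
Taking squared moduli in \eqref{eq:tangent} turns this into \eqref{eq:modulus}.
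\end{proof}

\section{Growth of a weighted energy}\label{sec:growth}

With $m$ as in \eqref{eq:threshold}, define smooth functions on $\R$ by
\[
 \Phi(s)=\sqrt{1+s^2}\,\cos(m\arctan s),\qquad \omega(s)=\frac{\Phi(s)}{1+s^2}.
\]
Then $0<\omega\le1$ on $(-L,L)$ and $\omega(\pm L)=0$. If $s=\tan\theta$, then $\Phi'(s)=\sin\theta\cos m\theta-m\cos\theta\sin m\theta$ and $\Phi''(s)=(1-m^2)\cos^3\theta\cos m\theta$. In other words,
\begin{equation}\label{eq:ode}
 (1+s^2)^2\,\Phi''(s)=-t_L^{-2}\,\Phi(s).
\end{equation}
The energy of a pair $(F,u)\in\cF\times L^2$ is
\[
 E(F,u)=\int_\R\omega(F')|V|^2\dd x.
\]

\begin{lemma}\label{lem:gain}
Let $\gamma=(t^{-2}-t_L^{-2})/4$. Under the hypothesis of Proposition~\ref{prop:update},
\begin{align}
 \limsup_{N\to\infty}\norm{f_N}_2^2&\le\norm f_2^2+C\epsilon^3\norm u_2^2,\label{eq:cost}\\
 \liminf_{N\to\infty}E(F_N,u_N)&\ge E(F,u)+\gamma\epsilon^2\int_\R a^2\omega(F')|V|^2\dd x-C\epsilon^3\norm u_2^2.\label{eq:gain}
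\end{align}
\end{lemma}

\begin{proof}
To obtain \eqref{eq:cost}, expand $\norm{f+(f_N-f)}_2^2$ and apply \eqref{eq:negligible}.

Next put $r_N=V_N-W_N$. Since $\omega(F_N')\ge0$,
\[
 E(F_N,u_N)\ge\int\omega(F_N')|W_N|^2+2\re\langle r_N,\omega(F_N')W_N\rangle.
\]
The vector $\omega(F_N')W_N$ differs from the fixed vector $\omega(s)V$ by at most $C\epsilon\norm u_2+o(1)$ in norm. By the two bounds in \eqref{eq:negligible}, the last term therefore has modulus at most $C\epsilon^3\norm u_2^2+o(1)$.

In the integral we may replace $F_N'$ by $s_N=s+(1+s^2)\eta$, with an error $o(1)$. By \eqref{eq:modulus}, Taylor's formula and \eqref{eq:ode},
\begin{align*}
 \omega(s_N)|W_N|^2
 &=\left(\frac{\Phi(s_N)}{1+s^2}+\frac{\epsilon^2a^2}{4t^2}\,\omega(s_N)\right)|V|^2\\
 &\ge\left(\omega(s)+\Phi'(s)\eta
 +\Bigl(\frac{\epsilon^2a^2}{4t^2}-\frac{\eta^2}{2t_L^2}\Bigr)\omega(s)-C\epsilon^3\right)|V|^2.
\end{align*}
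Here $\eta=\epsilon a\cos Nx$ and $\eta^2=\frac12\epsilon^2a^2(1+\cos2Nx)$. Since $|V|^2$ is integrable, the Riemann--Lebesgue lemma gives \eqref{eq:gain}.
\end{proof}

The constant in Lemma~\ref{lem:gain} does not depend on $F$, $u$, $a$ or $\epsilon$. For this reason a single refinement is enough.

\begin{proposition}\label{prop:planar}
If $0<t<t_L$, then
\[
 \inf\bigl\{\norm{(K_F-2\ii t)u}_2:F\in\cF,\ u\in C_c^\infty(\R),\ \norm u_2=1\bigr\}=0.
\]
\end{proposition}

\begin{proof}
Suppose not. By density there is a constant $A$ such that $\norm u_2\le A\norm f_2$ and $\norm V_2\le A\norm f_2$ for all $(F,u)\in\cF\times L^2$. Hence
\[
 \Lambda=\sup\{E(F,u):(F,u)\in\cF\times L^2,\ \norm f_2=1\}
\]
lies in $(0,A^2]$. By homogeneity, $E(F,u)\le\Lambda\norm f_2^2$ for every pair. Choose $L'\in(0,L)$ such that $\omega(s)\le\Lambda/(4A^2)$ for $L'\le|s|\le L$, and fix
\[
 0<\epsilon<\frac{L-L'}{1+L^2}.
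\]

Take any pair with $\norm f_2=1$ and $E(F,u)\ge\Lambda/2$. The set $\{|F'|\ge L'\}$ contributes at most $\Lambda/4$ to its energy. We can therefore choose a smooth $a$, with $0\le a\le1$ and compact support in the open set $\{|F'|<L'\}$, such that
\[
 \int_\R a^2\omega(F')|V|^2\dd x\ge\frac\Lambda5.
\]
On $\supp a$ we have $|s_N|\le L'+(1+L^2)\epsilon<L$, and elsewhere $F_N=F$. Thus $F_N\in\cF$ for large $N$, and so $E(F_N,u_N)\le\Lambda\norm{f_N}_2^2$. Since $\gamma>0$, Lemma~\ref{lem:gain} gives
\[
 E(F,u)+\frac{\gamma\Lambda}5\epsilon^2-CA^2\epsilon^3\le\Lambda(1+CA^2\epsilon^3).
\]
Now let $E(F,u)$ tend to $\Lambda$, keeping $\epsilon$ fixed. We find $\gamma\Lambda/5\le CA^2(1+\Lambda)\epsilon$, which is false for small $\epsilon$.
\end{proof}

\section{Lifting to higher dimensions}\label{sec:lifting}

Fix $d\ge2$. For $F\in\cF$, let $\Sigma_F=\{X\in\R^d:X_d=F(X_1)\}$, with the upward normal. For a bounded compactly supported density, define $D_{\Sigma_F}^*$ by the integral in \eqref{eq:adjoint}. It converges absolutely because $\Sigma_F$ is smooth.

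\begin{lemma}\label{lem:lifting}
Let $0<t<t_L$ and $\delta>0$. There are $F\in\cF$ and a bounded compactly supported density $\varphi$ on $\Sigma_F$ such that
\[
 \norm\varphi_{L^2(\Sigma_F)}=1,\qquad
 \norm{(D_{\Sigma_F}^*-\ii t)\varphi}_{L^2(\Sigma_F)}<\delta.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:planar}, choose $F\in\cF$ and $u\in C_c^\infty(\R)$ with $\norm u_2=1$ such that $f=(K_F-2\ii t)u$ satisfies $\norm f_2<(1+L^2)^{-1/4}\delta$. Write $X=(x,p,F(x))$ and $Y=(y,p',F(y))$, with $p,p'\in\R^{d-2}$. Put $j=|z_F'|$ and $r=|z_F(x)-z_F(y)|$. Then $\mathrm d\sigma=j\dd x\dd p$ and $n=(-F',0,1)/j$, so \eqref{eq:kernel} gives
\begin{equation}\label{eq:factor}
 j(x)\frac{(Y-X)\cdot n(X)}{|S^{d-1}|\,|X-Y|^d}=\frac12k_F(x,y)P_r(p-p'),\qquad
 P_r(p)=\frac{2\pi r^2}{|S^{d-1}|(r^2+|p|^2)^{d/2}}.
\end{equation}

If $d=2$, the variable $p$ is absent and $P_r=1$. The density $\varphi=u/j$ then satisfies $j(D_{\Sigma_F}^*-\ii t)\varphi=f/2$.

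If $d\ge3$, then $P_r(p)=r^{2-d}P_1(p/r)$ is a probability density, because
\[
 \int_{\R^{d-2}}\frac{\mathrm dp}{(1+|p|^2)^{d/2}}
 =\frac{|S^{d-3}|}{d-2}=\frac{|S^{d-1}|}{2\pi}.
\]
Fix $\chi\in C_c^\infty(\R^{d-2})$ with $\norm\chi_2=1$, let $\chi_\ell(p)=\ell^{-(d-2)/2}\chi(p/\ell)$, and take $\varphi=u(x)\chi_\ell(p)/j(x)$. By \eqref{eq:factor},
\[
 j(D_{\Sigma_F}^*-\ii t)\varphi=\frac12f(x)\chi_\ell(p)
 +\frac12\int_\R k_F(x,y)u(y)\,(P_r*\chi_\ell-\chi_\ell)(p)\dd y.
\]
By Cauchy--Schwarz and scaling, the squared $L^2(\mathrm dx\dd p)$ norm of the last integral is at most
\[
 \iint|k_F(x,y)|^2\norm{P_{r/\ell}*\chi-\chi}_2^2\dd x\dd y.
\]
The second factor is at most $4$ and tends to zero as $\ell\to\infty$. Since $k_F\in L^2(\R^2)$, so does the double integral.

In either case, with $\ell$ large when $d\ge3$, the bounds $1\le j\le(1+L^2)^{1/2}$ give
\[
 \norm{(D_{\Sigma_F}^*-\ii t)\varphi}_{L^2(\Sigma_F)}<(1+L^2)^{-1/4}\delta,\qquad
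 \norm\varphi_{L^2(\Sigma_F)}\ge(1+L^2)^{-1/4}.
\]
It remains to normalise $\varphi$.
\end{proof}

\section{Localisation and the bounded domain}\label{sec:gluing}

We insert small copies of these surfaces into the top face of a box. Points of $\R^d$ are now written $X=(x,x_d)$, with $x\in\R^{d-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(\lambda_q)_{q\ge1}$ be a dense sequence in $\{\ii t:0<t<t_L\}$. Lemma~\ref{lem:lifting} provides $F_q\in\cF$ and bounded compactly supported unit densities $\varphi_q$ on $\Sigma_q=\Sigma_{F_q}$ with
\begin{equation}\label{eq:model-residual}
 \norm{(D_{\Sigma_q}^*-\lambda_q)\varphi_q}_{L^2(\Sigma_q)}<1/q.
\end{equation}

\emph{The domain.}
Fix a smooth $\chi:\R^{d-1}\to[0,1]$ which equals one on $\{|x|\le1\}$ and is supported in $\{|x|<2\}$. Put $G_q(x)=F_q(x_1)\chi(x/\ell_q)$, with $\ell_q$ so large that
\begin{equation}\label{eq:radius}
 \norm{\nabla G_q}_\infty\le L,\qquad
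 \supp\varphi_q\subset\{|X|\le\ell_q/2\},\qquad
 \ell_q^{1-d}\norm{\varphi_q}_{L^1(\Sigma_q)}^2\le1/q.
\end{equation}
The first condition can be met because $F_q$ is bounded and $\norm{F_q'}_\infty<L$. Define
\[
 c_q=(2^{-q},0,\ldots,0)\in\R^{d-1},\qquad \rho_q=\frac{4^{-q-2}}{\ell_q},\qquad
 h(x)=\sum_{q\ge1}\rho_qG_q\Bigl(\frac{x-c_q}{\rho_q}\Bigr).
\]
The $q$th term is supported in the ball $|x-c_q|\le4^{-q}/8$, and so has modulus at most $4^{-q}L/8$. These balls are disjoint, lie in $\{|x|<3/4\}$, and accumulate only at the origin. Every partial sum has gradient bounded by $L$. Hence $\Lip(h)\le L$ and $|h(x)|\le L\min\{|x|^2,1/32\}$, and $h$ is smooth away from the origin.

Let $\Omega$ be given by \eqref{eq:domain}, and let $\Gamma=\partial\Omega$. Near each boundary point, $\Omega$ coincides with a box or with the subgraph of $h$, so it is a bounded Lipschitz domain. Stretching vertical segments gives a homeomorphism of a closed box onto $\overline\Omega$ which takes boundary to boundary. Thus $\Omega$ is simply connected and $\Gamma$ is connected.

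\emph{The densities.}
Put $X_q=(c_q,0)$, and let $\Gamma_q$ be the part of the top face over $|x-c_q|<\rho_q\ell_q$. The similarity $X\mapsto X_q+\rho_qX$ maps the part of $\Sigma_q$ over $|x|<\ell_q$ onto $\Gamma_q$ and preserves normals. Set
\[
 \psi_q(X_q+\rho_qX)=\rho_q^{-(d-1)/2}\varphi_q(X)
\]
on $\Gamma_q$, and $\psi_q=0$ on the rest of $\Gamma$. The $\psi_q$ are orthonormal. By homogeneity of the kernel and \eqref{eq:model-residual},
\[
 \norm{(D_\Gamma^*-\lambda_q)\psi_q}_{L^2(\Gamma_q)}<1/q.
\]
For large $q$, every $X\in\Gamma\setminus\Gamma_q$ satisfies $|X-X_q|\ge\rho_q\ell_q$, whereas $\supp\psi_q$ lies within distance $\rho_q\ell_q/2$ of $X_q$. At such points,
\[
 |(D_\Gamma^*-\lambda_q)\psi_q(X)|\le C_d\,\rho_q^{(d-1)/2}\norm{\varphi_q}_{L^1(\Sigma_q)}|X-X_q|^{1-d}.
\]
A ball of radius $r$ meets $\Gamma$ in measure at most $C_\Gamma r^{d-1}$. Summing over dyadic annuli about $X_q$ and using \eqref{eq:radius}, we obtain
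\[
 \norm{(D_\Gamma^*-\lambda_q)\psi_q}_{L^2(\Gamma\setminus\Gamma_q)}^2
 \le C_\Gamma'\,\rho_q^{d-1}\norm{\varphi_q}_{L^1(\Sigma_q)}^2(\rho_q\ell_q)^{1-d}\le C_\Gamma'/q.
\]
Hence $(D_\Gamma^*-\lambda_q)\psi_q\to0$ in $L^2(\Gamma)$.

\emph{The spectrum.}
Given $t\in[0,t_L]$, pass to a subsequence with $\lambda_q\to\ii t$. Then $D_\Gamma^*-\ii t$ maps an orthonormal sequence to a sequence tending to zero in norm. A Fredholm operator cannot do this, since it is bounded below on the orthogonal complement of its finite-dimensional kernel. Thus $\ii t\in\essspec(D_\Gamma^*)$, and so $-\ii t\in\essspec(D_\Gamma)$. As $D_\Gamma$ commutes with complex conjugation, \eqref{eq:main} follows.

Finally, $L^2_0(\Gamma)$ is a closed invariant subspace of codimension one. The restriction of $D_\Gamma^*-\ii t_L$ to it is therefore not Fredholm either. This gives $r(D_\Gamma^*;L^2_0(\Gamma))\ge t_L$.
\end{proof}

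\begin{remark}[Regularity of the boundary]
The estimates for $\psi_q$ hold, for large $q$, on any bounded Lipschitz domain that agrees with $\Omega$ near the origin. We may therefore round the edges of the box. In every dimension this gives a boundary which satisfies \eqref{eq:main}, is differentiable everywhere, and is $C^\infty$ except at one point. The corresponding planar observation for $t$ near $1/2$ is in \cite[Section~7]{CS}.
\end{remark}

\section*{Declaration of AI assistance}
This paper was written by Claude, an AI system. No step of the proof relies on machine computation.

\end{document}
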